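\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bs}{\mathbin{\natural}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Int}{int}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title[Automatic continuity for surfaces]{Automatic continuity for homeomorphism groups of surfaces with arbitrary end spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which surfaces have a homeomorphism group, or a mapping class group, with the automatic continuity property. The answer consists of three explicit conditions on the space of ends, and they hold exactly when every open subgroup of the mapping class group has countable abelianization. The result covers all connected surfaces without boundary that are orientable outside a compact set. For these surfaces it answers a question of Mann, and it removes the stability hypothesis from the classification of Bestvina, Domat and Rafi.
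\end{abstract}

\maketitle

\section{Introduction}

In \cite{Mann24}, Mann proved \emph{automatic continuity} for the group $\Homeo(M,X)$ of homeomorphisms of a manifold $M$ preserving a subset $X$: all its homomorphisms to separable topological groups are continuous. Her theorem builds on the compact case \cite{Ros,Mann16}. It requires $M$ to be compact or the interior of a compact manifold, and $X$ to be the union of a Cantor set and a finite set. In dimension two this is a statement about the surface $M-X$, and she asked which infinite type surfaces have a mapping class group with the same property \cite[Question 2.4]{Mann24}. Further positive examples were found by Vlamis \cite{Vla}, and negative ones by Domat and Dickmann \cite{Dom,Dic}. The strongest result so far is due to Bestvina, Domat and Rafi \cite{BDR}. They settle the question for orientable surfaces that are \emph{stable}, meaning that each end has a neighborhood of which it has arbitrarily small copies, and they give an unstable surface that their methods leave undecided.

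Here we answer the question with no stability assumption. Throughout, $\Sigma$ is a connected, second countable surface without boundary, orientable outside a compact set. We give $\Homeo(\Sigma)$ the compact-open topology and $\Map(\Sigma)=\Homeo(\Sigma)/\Homeo_0(\Sigma)$ the quotient topology. As in the works above, the positive direction goes through the following property, which implies automatic continuity \cite[Prop.~2]{RS}.

\begin{definition}
A topological group $G$ is \emph{Steinhaus with exponent $n$} if $W^n$ is a neighborhood of the identity for every symmetric set $W$ that has countably many left translates covering $G$.
\end{definition}

Let $E$ be the space of ends of $\Sigma$, and $E^g$ the closed set of nonplanar ends. Two ends have the same \emph{type} if some homeomorphism between clopen neighborhoods, respecting $E^g$, takes one to the other (compare \cite{MR}). An end, and its type, are \emph{discrete} if the end is not a limit of other ends of that type. For a discrete type $t$, let $L_t\subset E$ be the set of accumulation points of the ends of type $t$. We treat \emph{genus} as one more discrete type, with $L_{\mathrm{genus}}=E^g$. It occurs infinitely often in a clopen set that meets $E^g$, and does not occur in the other clopen sets.

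\begin{definition}\label{def:tel}
A discrete end $x$ is \emph{telescoping} if it has clopen neighborhoods $A_0\supset A_1\supset\cdots$ with intersection $\{x\}$, such that $x$ is the only end of its type in $A_0$, and every other type occurring in $A_0$ occurs infinitely often in each $A_k-A_{k+1}$.
\end{definition}

For instance, a puncture (an isolated planar end) is telescoping.

\begin{theorem}\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item $\Homeo(\Sigma)$ is Steinhaus with exponent $284$.
\item $\Homeo(\Sigma)$ has automatic continuity.
\item $\Map(\Sigma)$ has automatic continuity.
\item Every subgroup of countable index in $\Map(\Sigma)$ is open.
\item Every open subgroup of $\Map(\Sigma)$ has countable abelianization.
\item The ends of $\Sigma$ satisfy these three conditions.
\begin{itemize}
\item[(E1)] Every discrete end is telescoping.
\item[(E2)] Each clopen set $A\subset E$ contains only finitely many ends whose type occurs finitely often in $A$.
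\item[(E3)] Each clopen neighborhood $A$ of an end $x$ contains a clopen neighborhood $V$ of $x$ with the following property. For every discrete type $t$, any locally constant function on $L_t\cap A$ that is constant on types is constant on $L_t\cap V$.
\end{itemize}
\end{enumerate}
\end{theorem}

Condition (E1) corresponds to the telescoping condition of \cite{BDR}, where it is also noted that some of the obstructions survive without stability. Conditions (E2) and (E3) are new. They control sign and flux homomorphisms respectively, and none of the three conditions follows from the other two (Example \ref{ex}). The surfaces in Mann's theorem satisfy all three trivially. We make no claim about higher dimensions, or about surfaces with nonorientable ends.

The main difficulty is in the positive direction. Earlier proofs produce commutators by placing infinitely many copies of a subsurface near a single end, and near an unstable end there may be no such copies. Our substitute, Proposition \ref{prop:swindle}, cuts a homeomorphism into smaller and smaller pieces, at a cost of three commutators for each round of cutting.

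We first prove the implications $(2)\Rightarrow\cdots\Rightarrow(6)$ and give examples. Sections \ref{sec:tools}--\ref{sec:general} prove $(6)\Rightarrow(1)$.

\section{Mapping class groups}

A \emph{cap} is a connected orientable surface whose boundary is one circle; it may be compact. Subsurfaces of $\Sigma$ are closed subsets with compact boundary. For an orientable subsurface $R$, write $E(R)$ for its set of ends and $n_t(R)\in\{0,1,\dots,\infty\}$ for the number of its ends of type $t$, or for its genus when $t$ is genus. These numbers are the \emph{counts} of $R$.

The group $\Map(\Sigma)$ is Polish. The subgroups of classes supported outside a given compact set form a neighborhood basis of the identity.

\begin{proof}[Proof of $(2)\Rightarrow(3)\Rightarrow(4)\Rightarrow(5)$]
The first implication holds because $\Map(\Sigma)$ has the quotient topology. For the second, apply automatic continuity to the permutation action on cosets.

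Now assume (4), and let $H$ be an open subgroup. If $[H,H]$ is not open, choose $h_k\to1$ in $H-[H,H]$. The images of the $h_k$ generate a countable subgroup of $H/[H,H]$. Embed it in a countable divisible abelian group, and extend the embedding to a homomorphism on $H/[H,H]$. The kernel in $H$ has countable index and contains no $h_k$, contradicting (4). So $[H,H]$ is open, and hence has countable index.
\end{proof}

\begin{lemma}\label{lem:vanish}
Let $H<\Map(\Sigma)$ be open with countable abelianization. There is a compact set $K$ such that all homomorphisms from $H$ to abelian groups, and all homogeneous quasimorphisms on $H$, vanish on the classes supported outside $K$.
\end{lemma}

\begin{proof}
The set of products of $n$ commutators in $H$ is analytic, and it is nonmeager for some $n$. By Pettis' theorem \cite[9.9]{Kec}, the products of $2n$ commutators contain an open subgroup. A homogeneous quasimorphism is bounded on this subgroup, so it vanishes there.
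\end{proof}

The use of quasimorphisms against automatic continuity is due to Domat \cite{Dom}. We need the following known form of the construction.

\begin{lemma}\label{lem:qm}
Let $S$ be a connected, essential, finite type subsurface of complexity at least $2$ in an orientable surface. Let $H$ be a group of orientation-preserving mapping classes that contains those supported in $S$. If no element of $H$ moves $S$ off itself up to isotopy, then some homogeneous quasimorphism on $H$ is nonzero on a class supported in $S$.
\end{lemma}

\begin{proof}
Distinct translates of $S$ overlap, so their curve graphs satisfy the projection axioms (\cite[\S3]{Dom}, \cite[\S2]{HQR}). By \cite[4.2, 4.10, 4.17]{BBF}, $H$ acts on a hyperbolic graph in which the curve graph $\mathcal C(S)$ is convex, and distinct translates of $\mathcal C(S)$ have uniformly bounded projections to each other.

Following \cite{BF}, write $g_1\sim g_2$ if group elements carry arbitrarily long segments of a quasi-axis of $g_1$ close to a quasi-axis of $g_2$, respecting direction. The mapping class group of $\Int S$, acting on $\mathcal C(S)$, contains independent loxodromics $g_1\not\sim g_2$ \cite[Props.~6 and 11]{BF}. After taking powers we realize them by classes supported in $S$. An element of $H$ that carries a long segment of $\mathcal C(S)$ close to $\mathcal C(S)$ stabilizes $S$, so $g_1\not\sim g_2$ for $H$ as well. Under this hypothesis, \cite[Props.~2 and 5]{BF} provide a quasimorphism on $H$ that is unbounded on a cyclic subgroup of $\langle g_1,g_2\rangle$. Take its homogenization.
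\end{proof}

\begin{proof}[Proof of $(5)\Rightarrow(6)$]
\step{Condition (E1).} Let $x$ be a discrete end other than a puncture. Choose a cap $U$ around $x$ that contains no other end of its type and has essential boundary. The classes that preserve $U$ and its orientation form an open subgroup $H$, which acts on $\Int U$ and fixes $x$. Take $K$ from Lemma \ref{lem:vanish}, and let $U'\subset\Int U$ be any cap around $x$ disjoint from $K$. We claim that, for all types $t$ and all caps $D\subset\Int U'$ around $x$,
\begin{equation}\label{eq:counts}
n_t(D)=n_t(U'),\qquad n_t(U-D)=n_t(U-U').
\end{equation}

Suppose this fails for $D$. Counts are monotone under inclusion, so it also fails for smaller caps. After shrinking $D$, we can choose an essential, connected, finite type subsurface $S\subset U'-\Int D$ of complexity at least $2$ whose boundary includes $\partial U'$ and $\partial D$. By Lemmas \ref{lem:vanish} and \ref{lem:qm}, some $h\in H$ moves $S$ off itself. Since $h(S)$ separates $\partial U$ from $x$, it lies in $U-U'$ or in $D$. Hence
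\[
D\subset U'\subset h(D)\qquad\text{or}\qquad h(U')\subset D\subset U'.
\]
As $h$ preserves $U$ and all counts, monotonicity gives \eqref{eq:counts} in either case. This proves the claim.

Let $t$ occur in $U'$ and not be the type of $x$. By the first equality in \eqref{eq:counts}, $t$ occurs in every $D$, and therefore infinitely often. So $n_t(U-D)$ is infinite or unbounded as $D$ shrinks, and the second equality gives $n_t(U-U')=\infty$. Now iterate, setting $U_0=U'$ and $U_{k+1}=(U_k)'$, with the $U_k$ shrinking to $x$. Each such $t$ occurs in $U_{k+1}$, hence infinitely often in $U_k-U_{k+1}$. Thus $x$ is telescoping.

\step{Condition (E2).} Let $H$ be the stabilizer of $A$, an open subgroup, and take $K$ from Lemma \ref{lem:vanish}. If (E2) fails for $A$, there are ends $x_k\to x$ in $A$ of distinct types $t_k$, each occurring finitely often in $A$. The end $x$ cannot be telescoping, so by (E1) it is not discrete. Take a cap $D$ around $x$, disjoint from $K$, with $E(D)\subset A$. It contains disjoint homeomorphic neighborhoods of $x$ and of another end of the same type. For large $k$ it therefore contains two ends of type $t_k$. Exchange small homeomorphic caps around these two ends by a homeomorphism supported in $D$. This transposes the two ends and fixes the others of type $t_k$. So the sign of the action of $H$ on the ends of type $t_k$ in $A$ contradicts the choice of $K$.

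\step{Condition (E3).} Let $H$, $K$ and $D$ be as above, for a given end $x\in A$. We show that $V=E(D)$ works. Otherwise there are a discrete type $t$, a relatively clopen set $F\subset L_t\cap A$ that is a union of types in $A$, and ends $y\in F\cap V$ and $z\in(L_t-F)\cap V$. Choose a cap $B$ with $E(B)\cap L_t=F$.

For $h\in H$ the sets $E(B)$ and $E(hB)$ have the same intersection with $L_t$. So the number of ends of type $t$ in $E(hB)-E(B)$, minus the number in $E(B)-E(hB)$, is a well-defined integer $\Phi(h)$. If $t$ is genus, instead let $\Phi(h)$ be the genus of $hB\cap C$ minus the genus of $B\cap C$. Here $C$ is any compact subsurface containing $\partial B\cup h(\partial B)$ whose complement consists of caps of genus $0$ or $\infty$; the result does not depend on $C$. In both cases $\Phi\colon H\to\Z$ is a homomorphism, a flux map as in \cite{APV,MR}.

Choose a bi-infinite chain of disjoint homeomorphic caps in $D$, each with $n_t=1$, tending to $y$ in one direction and to $z$ in the other. For genus these are one-holed tori. For other types they exist by Lemma \ref{lem:count} below, which uses only (E1) and (E2). The shift along this chain is supported in $D$ and has $\Phi=\pm1$, contradicting the choice of $K$.
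\end{proof}

\begin{example}\label{ex}
The one-ended surface of infinite genus violates only (E1). We now build an unstable surface with automatic continuity, and surfaces that violate only (E2) or only (E3).

Cut the sphere minus a Cantor set into pairs of pants along a binary tree. Let $\mathsf C(S_1,\dots,S_k)$ be the result of taking, in every pair of pants, the connected sum with a copy of each surface $S_i$. Define $\mathsf P(S_1,\dots,S_k)$ in the same way from the plane cut into annuli. For a sequence $(S_n)$, let $\mathsf T(S_n)$ be obtained by attaching $S_n$ to each pair of pants of depth $n$. In each case call the original ends the \emph{spine}. Put
\begin{gather*}
a_0=\mathsf C(S^2),\qquad b_0=\mathsf C(\R^2),\qquad c_0=\mathsf C(T^2),\\
a_{n+1}=\mathsf C(b_n,c_n),\qquad b_{n+1}=\mathsf C(a_n,c_n),\qquad c_{n+1}=\mathsf C(a_n,b_n).
\end{gather*}
Each of these spines consists of a single type, which we say has \emph{level} $n$ for $a_n,b_n,c_n$. Inductively, the three types of level $n$ are distinct, each occurs in just one of $a_n,b_n,c_n$, and none occurs at lower levels. Indeed, the types of level $n+1$ are recognized by which two types of level $n$ accumulate on them. The spines of $d_n=\mathsf C(a_n,b_n,c_n)$ and $e_n=\mathsf P(a_n,b_n,c_n)$ are accumulated by all three types of level $n$ and by none of level $n+1$, which distinguishes them for different $n$.

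In all three surfaces below, the spine types of $b_0$ and $c_0$ are dense in $L_{\mathrm{puncture}}$ and $L_{\mathrm{genus}}$ respectively. So (E3) holds for punctures and for genus.
\begin{itemize}
\item In $\mathsf T(d_n)$ the only discrete ends are punctures, so automatic continuity holds. Its spine ends are unstable, since each neighborhood contains the spine type of some $d_n$ and a smaller neighborhood does not. The spines are arranged like the colored Cantor sets $C\times\{1/n\}\to C\times\{0\}$, a configuration left open in \cite{BDR}.
\item In $\mathsf T(e_n)$ the spine end of each $e_n$ is telescoping, and its type occurs finitely often. Only (E2) fails.
\item In $\mathsf T(\mathsf C(a_n,b_n,c_n,e_0))$, let $t$ be the spine type of $e_0$. The spines of the copies of the $n$th summand form a clopen subset of $L_t$ that is a union of types. These sets accumulate on the main spine, and only (E3) fails.
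\end{itemize}
\end{example}

\begin{question}
Are (2) and (5) still equivalent for surfaces with nonorientable ends? Does the analogue of (5) characterize automatic continuity for $\Homeo(X)$, where $X$ is a closed subset of a Cantor set?
\end{question}

\section{General tools}\label{sec:tools}

In this section we assume (E1) and (E2). Let $G=\Homeo(\Sigma)$, and let $G(R)$ be the group of homeomorphisms whose support lies in the interior of $R$.

We will form boundary connected sums $D\bs D'$ of caps, regarded as abstract surfaces. Counts add under this operation, and (E1) and (E2) persist. A cap is homeomorphic to $D_1\bs\cdots\bs D_m$ exactly when it contains disjoint copies of the $D_i$ whose complement is compact and planar. (We pass to closures of complements without comment.)

A cap $D$ \emph{absorbs} $D'$ if every type occurring in $D'$ occurs infinitely often in $D$. It is \emph{ample} if it absorbs itself. A \emph{unit} of a discrete type $t$ is a one-holed torus if $t$ is genus. Otherwise it is a cap of genus $0$ or $\infty$ whose end space is a neighborhood $A_0$, as in Definition \ref{def:tel}, of an end of type $t$. A unit of type $t$ has $n_t=1$, and its other counts are $0$ or $\infty$ and depend only on $t$. It is absorbed by any cap with $n_t=\infty$.

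\begin{lemma}\label{lem:count}
(a) Every cap $D$ is the boundary sum of finitely many units and an ample cap $D^\circ$, whose types are those occurring infinitely often in $D$.

(b) Caps with the same counts are homeomorphic. In particular, $D\bs D'\cong D$ whenever $D$ absorbs $D'$.
\end{lemma}

\begin{proof}
Call a clopen set of ends ample if each of its types occurs in it infinitely often. A clopen set with the same types as an ample set $A$ is again ample. Indeed, the ends of any given type in $A$ accumulate at some $y\in A$, and hence at every end of the type of $y$. Note also that the set $O(A)$ of ends whose type occurs in $A$ is open.

(a) By (E2), only finitely many ends have a type of finite count in $D$, and these ends are discrete. Choose disjoint neighborhoods $A_0$ for them as in Definition \ref{def:tel}, and remove the smaller neighborhoods $A_1$. Since the sets $A_0-A_1$ stay behind, what remains is ample and has the stated types. If $D$ has finite genus, also split off one-holed tori.

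(b) By the classification of surfaces \cite{Ric}, it suffices to show that clopen sets $A,B$ with the same counts are homeomorphic by a map respecting $E^g$. We use Vaught's back-and-forth method. It is enough to match any clopen partition $A=A'\sqcup A''$ with a partition $B=B'\sqcup B''$ having the same counts. For then, refining alternately on the two sides, we get matched partitions with mesh tending to zero. They define a homeomorphism, which respects the closed set $E^g$ because matched pieces both meet it or both miss it.

Remove from $A'$ and from $A''$ the neighborhoods of their ends of finite count, as in (a). Choose distinct ends of $B$ with the same types as these, and remove neighborhoods of them in the same way. This removes every end of finite count in $B$. After matching the removed sets with each other, we may assume that $A',A'',B$ are ample, and that the types of $B$ are those of $A'$ together with those of $A''$.

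We first split $B$ into two clopen sets that both contain all its types. Each end of $B$ has a companion of the same type. So there are a clopen partition $B=V_1\sqcup\dots\sqcup V_m$ and a type-preserving map $\varphi\colon B\to B$ that takes each $V_i$ homeomorphically to a clopen set disjoint from $V_i$. Put $Y_0=\emptyset$ and
\[
Y_i=Y_{i-1}\cup\bigl(V_i-(\varphi(Y_{i-1})\cup\varphi^{-1}(Y_{i-1}))\bigr).
\]
Then $Y=Y_m$ is clopen, $\varphi(Y)\subset B-Y$, and $B-Y\subset\varphi(Y)\cup\varphi^{-1}(Y)$. Hence $Y$ and $B-Y$ both contain all the types of $B$.

Each end of $A'$ has a neighborhood that embeds in $Y$. By compactness, $Y$ contains a clopen set with exactly the types of $A'$. Likewise $B-Y$ contains a clopen set with exactly the types of $A''$. Divide the rest of $B$ into a clopen subset of $O(A')$ and a clopen subset of $O(A'')$, and add these to the two sets just found. The resulting $B'$ and $B''$ have the types of $A'$ and $A''$, so they are ample and have the required counts.
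\end{proof}

Part (b) applies equally to connected orientable surfaces with any fixed number of boundary circles, and the homeomorphism can be taken to preserve orientation. We use the resulting change of coordinates principle freely. If two finite families of disjoint caps in a connected orientable subsurface $R$ have complements with the same counts, then any orientation-preserving homeomorphism between the families extends to an element of $G(R)$. In particular, disjoint homeomorphic caps can be permuted by $G(R)$.

\begin{lemma}\label{lem:deep}
Let $R$ be an ample cap and $C$ a compact set. Then $\Int R$ contains disjoint ample caps $T_1,\dots,T_m,R'$ such that the $T_j$ miss $C$ and $T_1\bs\cdots\bs T_m\cong R'\cong R$.
\end{lemma}

\begin{proof}
Since $R\cong R\bs R$, it contains disjoint copies $R'$ and $R''$ of itself. Choose finitely many disjoint caps $D_j\subset R''-C$ containing all ends of $R''$, and let $T_j=D_j^\circ$. Every type of $R$ occurs infinitely often in some $D_j$.
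\end{proof}

Fix from now on a symmetric set $W\subset G$ with $G=\bigcup_i g_iW$. By the Baire category theorem, $W^2$ is dense in a neighborhood of the identity. We will use density in the following form.

\begin{lemma}\label{lem:open}
Let $R,R'$ be subsurfaces. If some $g$ in the closure of $W^2$ satisfies $g(R)\subset\Int R'$, then so do all elements of $W^2$ sufficiently close to $g$.
\end{lemma}

\begin{proof}
Choose a point in each of the finitely many components of $\Sigma-\Int R'$. For $h$ near $g$, we have $h(\partial R)\subset\Int R'$, and none of the chosen points lies in $h(R)$. By connectedness, each of these components misses $h(R)$.
\end{proof}

The next lemma is the diagonal argument of \cite{Ros,Mann16,Mann24}.

\begin{lemma}\label{lem:diag}
Let $R_1,R_2,\dots$ be disjoint closed sets such that every sequence $f_n\in G(R_n)$ combines to a homeomorphism of $\Sigma$ (for example, a locally finite family). Then for some $n$, every commutator $[a,b]$ with $a,b\in G(R_n)$ lies in $W^8$.
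\end{lemma}

\begin{proof}
Suppose a direct product $\Gamma=\prod_{i\in\N}\Gamma_i$ is a subgroup of $G$. Then $g_iW\cap\Gamma$ projects onto $\Gamma_i$ for some $i$. Otherwise, choosing an omitted element in each coordinate would give an element of $\Gamma$ lying in no $g_iW$. Dividing by an element of $g_iW\cap\Gamma$ with trivial $i$th coordinate, we see that $W^2\cap\Gamma$ projects onto $\Gamma_i$.

Partition $\N$ into infinitely many infinite sets, and group the factors of $\prod_nG(R_n)$ accordingly. We obtain an infinite set $\Lambda$ such that $W^2\cap\prod_nG(R_n)$ projects onto $\Gamma'=\prod_{n\in\Lambda}G(R_n)$. A second application gives $n\in\Lambda$ such that $W^2\cap\Gamma'$ projects onto $G(R_n)$. Given $a,b\in G(R_n)$, choose $a'\in W^2\cap\prod_nG(R_n)$ projecting to $a\in\Gamma'$, and $b'\in W^2\cap\Gamma'$ projecting to $b$. Then $[a,b]=[a',b']\in W^8$.
\end{proof}

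Finally, we quote a result of Burago, Ivanov and Polterovich.

\begin{lemma}[{\cite[Theorem 2.2]{BIP}}]\label{lem:BIP}
Let $H<\Gamma$ and $\sigma\in\Gamma$, and suppose the subgroups $\sigma^iH\sigma^{-i}$, $0\le i\le k$, commute pairwise. Then a product of $k$ commutators in $H$ is a product of two commutators in $\Gamma$.
\end{lemma}

\section{First case: telescoping ends}

Let $U\subset\Sigma$ be a finite disjoint union of noncompact units. In each of them choose a sequence of disjoint curves, beginning with the boundary, that bound nested caps shrinking to the telescoping end. For integers $0\le p<q$, let $U[p,q]$ be the union over all components of the regions between the $p$th and $q$th curves. Define $U[p,\infty)$ similarly.

By Definition \ref{def:tel} we can space the curves so that, within one component, all these regions have the same counts, each $0$ or $\infty$. Consequently, for any increasing sequences $(p_k)$ and $(q_k)$ starting at $0$, some element of $G(U)$ takes $U[p_k,p_{k+1}]$ onto $U[q_k,q_{k+1}]$ for all $k$.

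Borrowing a term from \cite{BDR}, a \emph{brick} is the image under an element of $G(U)$ of a set $\bigcup_kU[p_k,q_k]$ with $0<p_1<q_1<p_2<\cdots$. Any two bricks are related by $G(U)$. So, by moving the system of curves, we may put a given brick in whichever such form is convenient.

\begin{proposition}\label{prop:tel}
If the closure of $W^2$ contains $G(U)$, then $G(U[1,\infty))\subset W^{144}$.
\end{proposition}

The proof follows the scheme of \cite{RS,Mann24,BDR}. Step 2 is needed because a homeomorphism supported in a brick need not be a commutator there.

\begin{proof}
\step{Step 1. Each $f\in G(U[1,\infty))$ is a product of two homeomorphisms supported in bricks.}
The map $f$ preserves each component of $U$ and fixes its telescoping end. So we can choose integers with $1\le p_k<q_k$ and $q_k+3<r_k<p_{k+1}$ such that
\[
f(U[q_k,q_k+3])\subset U[p_k+1,r_k-1].
\]
In each component, the complement of this image in $U[p_k,r_k]$ consists of two regions. One contains the corresponding part of $U[p_k,p_k+1]$ and the other that of $U[r_k-1,r_k]$, so both have the usual counts. Hence some $h_k\in G(U[p_k,r_k])$ agrees with $f$ on $U[q_k,q_k+3]$. The product $h=\prod h_k$ is supported in a brick, and $h^{-1}f$ is supported in the brick $U[1,q_1+1]\cup\bigcup_kU[q_k+2,q_{k+1}+1]$.

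\step{Step 2. A homeomorphism supported in a brick is a product of two commutators, each having both entries supported in a common brick.}
Write the homeomorphism as $f=\prod_{k\ge1}f_k$, with $f_k\in G(B_k)$ and $B_k=U[4k,4k+1]$. Choose $\tau_k\in G(U[4k-1,4k+6])$ with $\tau_k(B_k)=B_{k+1}$. Starting from $u_0'=1$, define $u_k\in G(B_k)$ and $u_k'=\tau_ku_k\tau_k^{-1}\in G(B_{k+1})$ recursively by
\[
f_k=(u'_{k-1})^{-1}u_k\quad(k\text{ odd}),\qquad f_k=u_k(u'_{k-1})^{-1}\quad(k\text{ even}).
\]
Then $[u_k,\tau_k]=u_k(u'_k)^{-1}$. Comparing the two sides on each $B_k$ shows that
\[
f=\prod_{k\text{ even}}[u_k,\tau_k]\cdot\prod_{k\text{ odd}}[u_k,\tau_k].
\]
For $k$ of a fixed parity, the sets $U[4k-1,4k+6]$ are disjoint and form a brick. So each of the two products is a single commutator of the required kind.

\step{Step 3. If $a$ and $b$ are supported in a common brick, then $[a,b]\in W^{36}$.}
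Write the brick as $\bigcup_{k\ge1}I_k$ with $I_k=U[4k,4k+3]$, and put $I_\Lambda=\bigcup_{k\in\Lambda}I_k$. By Lemma \ref{lem:diag}, there is an infinite set $\Lambda$ such that all commutators in $G(I_\Lambda)$ lie in $W^8$.

Choose uncountably many infinite sets $\Lambda_\alpha\subset\Lambda$ with pairwise finite intersections. If $\Lambda_\alpha=\{\lambda_1<\lambda_2<\cdots\}$, let $J_j$ be the region between $I_{\lambda_j}$ and $I_{\lambda_{j+1}}$. Choose $h_\alpha\in G(U)$ taking $I_{\lambda_j}$ onto $J_j$, and $J_j$ onto $I_{\lambda_{j+1}}$, for all $j\geq1$. Both $h_\alpha$ and $h_\alpha^{-1}$ then take $I_k$ into $I_{\Lambda_\alpha}$ for all large $k\notin\Lambda_\alpha$.

Two of these maps, $h_\alpha$ and $h_\beta$, lie in the same translate of $W$, so $w=h_\beta^{-1}h_\alpha\in W^2$. For large $k\notin\Lambda_\alpha$, the set $h_\alpha(I_k)$ lies in some $I_\lambda$ with $\lambda$ large and outside $\Lambda_\beta$. Hence $w(I_k)\subset I_\Lambda$. Symmetrically, $w^{-1}(I_k)\subset I_\Lambda$ for large $k\notin\Lambda_\beta$. We can therefore partition the indices into $N_1,N_2$ and a finite set $N_3$, with $w(I_{N_1})\subset I_\Lambda$ and $w^{-1}(I_{N_2})\subset I_\Lambda$. For $\lambda\in\Lambda$, some element of $G(U)$ takes $I_{N_3}$ into $U[4\lambda+1,4\lambda+2]$. By Lemma \ref{lem:open}, some element of $W^2$ takes it into $I_\lambda$.

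Now $[a,b]$ is the product of its restrictions to the three sets $I_{N_i}$. Each is conjugate by an element of $W^2$ to a commutator in $G(I_\Lambda)$, so each lies in $W^{12}$.

\medskip
Together the three steps give the exponent $2\cdot2\cdot36=144$.
\end{proof}

\section{General case}\label{sec:general}

We now assume all of (E1)--(E3). For an ample cap $P\subset\Sigma$, let $N(P)$ be the set of $f\in G(P)$ that agree on every compact set with some element of $[G(P),G(P)]$. This definition is invariant under homeomorphisms, and $N(Q)\subset N(P)$ when $Q\subset P$. We first show that $N(P)$ is large. This is the only place where (E3) is used.

\begin{proposition}\label{prop:open}
For each ample cap $P$ there is a compact set $K\subset P$ such that every element of $G(P)$ fixing $K$ pointwise lies in $N(P)$.
\end{proposition}

\begin{proof}
Call a cap $Q\subset\Int P$ \emph{roomy} if its complement in $P$ has the same counts as $P$. Any two homeomorphic roomy caps are related by $G(P)$. Since $P\cong P\bs P$, compactness gives finitely many disjoint roomy caps $V$, with compact complement in $P$, such that each $E(V)$ has the property in (E3) for $A=E(P)$. Let $K$ be a compact neighborhood of their complement. It suffices to show that $G(V)\subset N(P)$ for each such $V$.

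Fix a compact set $C\subset P$. Let $\chi$ be the quotient map of $G(P)$ by the subgroup generated by the commutators and the elements fixing $C$ pointwise. Its target is abelian, and we write it additively. We must show that $\chi$ vanishes on $G(V)$.

\step{Step 1. The map $\chi$ vanishes on compactly supported elements.}
The identity component of the group of compactly supported homeomorphisms of $\Int P$ is perfect, by fragmentation \cite{EK} and Anderson's trick \cite{And}. So this is a question about mapping classes of compact subsurfaces. If $P$ has infinite genus we are done, because these mapping class groups are perfect in genus at least three \cite[Ch.~5]{FM}.

Otherwise $P$ is planar. Choose three disjoint copies of $P$ in $P$ with compact complement. Any compact subset of $\Int P$ lies in a holed disc, each of whose holes is a cap inside one of the three copies. Its mapping class group is generated by Dehn twists about curves enclosing one or two holes \cite[Ch.~9]{FM}, and such a curve bounds a roomy cap $Q$. Choose disjoint copies $Z,Z'$ of $P$ outside $Q$, with $Q\bs Z\bs Z'$ roomy. The lantern relation equates the product of the twists about the boundaries of
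\[
Q,\ Z,\ Z',\ Q\bs Z\bs Z'\qquad\text{with that for}\qquad Q\bs Z,\ Q\bs Z',\ Z\bs Z'.
\]
The last six caps are roomy and homeomorphic to $P$, so their twists have the same image under $\chi$. Hence the twist about $\partial Q$ has image zero.

\step{Step 2. Markings.}
Choose disjoint caps $D_l\subset P-C$ with compact complement in $P$. Let $Z_1,\dots,Z_r$ be the ample caps $D_l^\circ$, each listed twice. Their boundary sum is homeomorphic to $P$. Since $D_l\cong D_l\bs D_l^\circ$, each $Z_i$ has a roomy copy disjoint from $C$. By conjugation, $\chi$ vanishes on $G(Z)$ for every roomy copy $Z$ of $Z_i$.

A \emph{marking} of an oriented cap $B$ is a tuple $\mu=(B_1,\dots,B_r)$ of disjoint caps in $\Int B$, possibly discs, with compact planar complement, such that $Z_i$ absorbs $B_i$. Given a marking, place $B,Z_1,\dots,Z_r$ disjointly in $P$, preserving orientation and with compact planar complement. Join each $B_i$ to $Z_i$ by a band, to get disjoint caps $Z_i(\mu)\cong Z_i$. These are roomy, because each $Z_i$ was listed twice. For two markings $\mu,\nu$ of $B$, choose $g\in G(P)$ with $g(Z_i(\mu))=Z_i(\nu)$ for all $i$, and put
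\[
\delta(\mu,\nu)=\chi(g).
\]

This does not depend on the choices. Different systems of bands are related by a compactly supported homeomorphism. An element preserving every $Z_i(\mu)$ is a product of elements of the groups $G(Z_i(\mu))$ and a compactly supported element. Different placements are related by $G(P)$, which only conjugates $g$. It follows that
\[
\delta(\mu,\nu)+\delta(\nu,\rho)=\delta(\mu,\rho),\qquad \delta(\mu,f\mu)=\chi(f)\quad\text{for }f\in G(B).
\]
In particular, $\delta$ is unchanged when a marking is moved by a compactly supported homeomorphism.

Markings of $B$ and $B'$ combine by band sums to a marking of $B\bs B'$, and
\[
\delta(\mu\bs\mu',\nu\bs\nu')=\delta(\mu,\nu)+\delta(\mu',\nu').
\]
To see this, change one summand at a time. When $\mu'=\nu'=(B'_1,\dots,B'_r)$, use $B_i'\bs Z_i\cong Z_i$ in place of $Z_i$ in the definition of $\delta(\mu,\nu)$.

\step{Step 3. The cost of moving one cap.}
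If $Z_i$ absorbs $B$, let $\mu_i$ be the marking whose $i$th cap is $B$ minus a collar and whose other caps are discs. When $Z_i$ and $Z_j$ both absorb $B$, put $s(B;i,j)=\delta(\mu_i,\mu_j)$. This depends only on $i$, $j$ and the homeomorphism type of $B$, and it is additive in $B$. Therefore it vanishes when $B$ is ample, since then $B\cong B\bs B$.

Let $b_t$ be a unit of a discrete type $t$ occurring in $P$. By the cocycle identity,
\[
s(b_t;i,j)=\varphi_t(j)-\varphi_t(i)
\]
for some function $\varphi_t$ on the set of indices $i$ such that $t$ occurs in $Z_i$.

Suppose that the type of an end $y\in L_t$ occurs in both $Z_i$ and $Z_j$. A small cap $D$ around $y$ is absorbed by both, and $D^\circ$ absorbs $b_t$. Additivity gives $s(b_t;i,j)=0$. So we may define a function on $L_t\cap E(P)$ by sending $y$ to $\varphi_t(i)$, for any $i$ such that the type of $y$ occurs in $Z_i$. This function is locally constant and constant on types. By (E3), it is constant on $L_t\cap E(V)$.

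\step{Step 4. Conclusion.}
The cap $V$ has a marking $\mu=(V_1,\dots,V_r)$. Indeed, take a clopen partition of $E(V)$ subordinate to the open sets $O(E(Z_i))$, and assign any leftover genus to an index $i$ for which $Z_i$ has infinite genus.

Let $f\in G(V)$. By Lemma \ref{lem:count}(a), there is a compact subsurface $F\subset V$ that contains the complements of $\bigcup V_i$ and $\bigcup f(V_i)$, and whose complementary caps are all units or ample. The genus of $F$ is carried by disjoint one-holed tori in $F\cap\bigcup V_i$, and also by disjoint one-holed tori in $F\cap\bigcup f(V_i)$. A homeomorphism supported in $F$ takes the second family to the first. Composing $f$ with it does not change $\chi(f)$, so we may assume that the families coincide.

These tori and the complementary caps of $F$ form a family $\mathcal B$ of disjoint caps with compact planar complement in $V$. Each $b\in\mathcal B$ is a unit or ample, and lies in one $V_{i(b)}$ and in one $f(V_{j(b)})$. Up to compactly supported homeomorphisms, $\mu$ and $f\mu$ are the band sums of the markings $\mu_{i(b)}$ and $\mu_{j(b)}$ respectively. Hence
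\[
\chi(f)=\sum_{b\in\mathcal B}s(b;i(b),j(b))=\sum_t\sum_i m_t(i)\,\varphi_t(i),
\]
where $m_t(i)$ is the number of units of type $t$ from $\mathcal B$ in $f(V_i)$, minus the number in $V_i$.

For each $t$ we have $\sum_im_t(i)=0$. If $n_t(V_i)$ is finite, then both numbers equal $n_t(V_i)=n_t(f(V_i))$, so $m_t(i)=0$. If $n_t(V_i)$ is infinite, then $V_i$ has an end in $L_t$, so $\varphi_t(i)$ is the constant found in Step 3. Thus each inner sum vanishes, and $\chi(f)=0$.
\end{proof}

Next we turn approximation by products of commutators into an exact factorization of bounded length. By a \emph{triple} $(T,P,R)$ we mean a cap $T$ together with disjoint, homeomorphic, ample caps $P,R\subset\Int T$.

\begin{proposition}\label{prop:swindle}
For any triple $(T,P,R)$, every $u\in N(P)$ is a product of six commutators in $G(T)$.
\end{proposition}

\begin{proof}
\step{Step 1. One round of cutting.}
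Given a compact set $C$, choose $T_1,\dots,T_m,R'\subset\Int R$ as in Lemma \ref{lem:deep}. Complete each $T_j$ to a triple $(T_j,P_j,R_j)$ with $P_j\cong R_j\cong T_j$, and put $S=T-\bigcup_j\Int R_j$. We claim that there are $u_j\in N(P_j)$ such that $u(\prod_ju_j)^{-1}$ is a product of three commutators in $G(S)$.

Since $P\cong P_1\bs\cdots\bs P_m$, it contains disjoint caps $Q_j\cong P_j$ with compact complement. Apply the definition of $N(P)$ to a compact neighborhood of this complement that also contains the sets given by Proposition \ref{prop:open} for the $Q_j$. We obtain
\[
u=cv,\qquad c\in[G(P),G(P)],\qquad v=\textstyle\prod_jv_j,\quad v_j\in N(Q_j).
\]
Say $c$ is a product of $k$ commutators in $G(P)$. The cap $R'\subset S$ contains $k$ disjoint copies of $P$, and some element of $G(S)$ permutes $P$ and these copies cyclically. By Lemma \ref{lem:BIP}, $c$ is a product of two commutators in $G(S)$. Finally, choose $\tau\in G(S)$ exchanging $Q_j$ and $P_j$ for every $j$, and put $u_j=\tau v_j\tau^{-1}$. Then $u(\prod_ju_j)^{-1}=c\,[v,\tau]$, proving the claim.

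\step{Step 2. Iteration.}
Apply Step 1 to each new triple and its element $u_j$, and continue indefinitely, letting $C$ run through an exhaustion of $\Sigma$. In each generation there are finitely many triples, and they are pairwise disjoint. Let $u^{(n)}$ be the product of the elements of generation $n$, with $u^{(0)}=u$. Let $S^{(n)}$ be the union of the sets $S$ used in passing from generation $n$ to generation $n+1$. Then $u^{(n)}(u^{(n+1)})^{-1}$ is a product of three commutators in $G(S^{(n)})$.

The sets $S^{(n)}$ form a locally finite family. Moreover, $S^{(n)}$ and $S^{(n')}$ are disjoint for $n'\ge n+2$, because $S^{(n')}$ lies inside the caps $R_j$ that were removed in forming $S^{(n)}$. The supports of the $u^{(n)}$ are pairwise disjoint and locally finite, so
\[
u=\prod_{n\text{ even}}u^{(n)}(u^{(n+1)})^{-1}\cdot\prod_{n\text{ odd}}u^{(n)}(u^{(n+1)})^{-1}.
\]
Within each of the two products the sets $S^{(n)}$ are disjoint. So each is a product of three commutators in $G(T)$.
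\end{proof}

\begin{proof}[Proof of $(6)\Rightarrow(1)$]
Fix a metric on $\Sigma$. Choose a compact subsurface $K_0$ and $\epsilon>0$ such that the closure of $W^2$ contains every homeomorphism that moves each point of $K_0$ by less than $\epsilon$. Enlarging $K_0$, we may assume that its complementary components are caps of genus $0$ or $\infty$.

\step{Step 1. There is a compact set $K$ such that every homeomorphism fixing $K$ pointwise lies in $W^{248}$.}
In each complementary cap of $K_0$, choose disjoint units around the ends whose type has finite count in that cap. Let $U$ be the union of all these units. By Proposition \ref{prop:tel},
\[
G(U[1,\infty))\subset W^{144}.
\]
As in Lemma \ref{lem:count}(a), the remaining ends of each complementary cap are the ends of an ample cap $D_l$ inside it, disjoint from $U[1,\infty)$.

Apply Lemma \ref{lem:deep} repeatedly in each $D_l$, continuing each time inside the spare cap $R'$. This gives a locally finite sequence of disjoint closed sets, each a finite disjoint union of ample caps, such that the caps of one set that lie in $D_l$ have boundary sum homeomorphic to $D_l$. By Lemma \ref{lem:diag}, one of these sets, say $T_1\cup\dots\cup T_m$, has all commutators of $G(\bigcup T_j)$ in $W^8$. Choose triples $(T_j,P_j,R_j)$ with $P_j\cong T_j$. Proposition \ref{prop:swindle} gives
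\[
\textstyle\prod_jN(P_j)\subset W^{48}.
\]

Since $D_l\cong D_l\bs D_l$, there are pairwise disjoint caps $Q_j',Q_j''\cong P_j$, each lying in the same $D_l$ as $P_j$, whose union has compact complement in $\bigcup D_l$. In each $D_l$, the complements of $\bigcup Q_j'$ and of $\bigcup P_j$ both have the same counts as $D_l$. So some element of $\prod_lG(D_l)$ takes every $Q_j'$ into $\Int P_j$. By Lemma \ref{lem:open}, so does some element of $W^2$. Hence $\prod_jN(Q_j')\subset W^{52}$, and likewise $\prod_jN(Q_j'')\subset W^{52}$.

The sets $U[1,\infty)$, $Q_j'$ and $Q_j''$ are disjoint and have compact complement in $\Sigma$. Let $K$ be a compact neighborhood of this complement that contains the sets given by Proposition \ref{prop:open} for all the $Q_j'$ and $Q_j''$. A homeomorphism fixing $K$ pointwise then lies in $W^{144}W^{52}W^{52}=W^{248}$.

\step{Step 2. The compact part.}
This is as in \cite{Ros,Mann16}. Using a fine handle decomposition, cover $K$ by the interiors of three sets $O_1,O_2,O_3$, each a finite disjoint union of closed discs of diameter less than $\epsilon$. By Edwards--Kirby fragmentation \cite{EK}, every homeomorphism sufficiently close to the identity can be written as $f_1f_2f_3f'$, where $f_i\in G(O_i)$ and $f'$ fixes $K$ pointwise.

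In the interior of each disc of $O_i$, choose a sequence of disjoint discs shrinking to a point. Apply Lemma \ref{lem:diag} to the unions of the $n$th discs. A homeomorphism supported in the interior of a disc is a commutator there \cite{And}. So we obtain a set $O_i'$, consisting of one disc inside each disc of $O_i$, with $G(O_i')\subset W^8$. The support of $f_i$ lies in a union of slightly smaller discs, which some element of $G(O_i)$ moves into $\Int O_i'$. By Lemma \ref{lem:open}, so does some element of $W^2$, and therefore $f_i\in W^{12}$.

Thus $W^{36}W^{248}=W^{284}$ is a neighborhood of the identity. Since $(1)\Rightarrow(2)$ is \cite[Prop.~2]{RS}, this completes the proof of Theorem \ref{thm:main}.
\end{proof}

\end{document}
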